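\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\df}{\bf\em}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\Baire}{\mathcal N}
\newcommand{\Hier}{\mathcal H}
\newcommand{\Alp}{\mathsf A}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\PI}{\boldsymbol{\Pi}^1_2}
\newcommand{\SI}{\boldsymbol{\Sigma}^1_2}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\FBU}{\mathrm{FBU}}
\newcommand{\Diff}{\mathrm{Diff}^\infty}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{The complexity of ergodic universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A homeomorphism of a compact metric space is universal if every non-atomic ergodic system of smaller entropy is isomorphic to one of its invariant measures. Krieger asked which homeomorphisms are universal. We prove that there is no criterion logically simpler than the definition: universality is a complete $\PI$ property, both for minimal subshifts and for $C^\infty$ diffeomorphisms of any closed manifold of dimension at least three. Almost Borel universality is complete for the dual class $\SI$, so the two notions differ. Borel conjugacy of diffeomorphisms is also $\SI$-complete. The proofs rest on a realization theorem that prescribes which systems embed into a minimal subshift. As a corollary, any given ergodic system of finite entropy can be the only one that is missing.
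\end{abstract}

\maketitle

\section{Introduction}\label{intro}

By an {\df ergodic system} we mean an invertible ergodic measure-preserving transformation of a non-atomic Lebesgue probability space. Such a system {\df embeds} into a homeomorphism $S$ of a compact metric space $Y$ if it is isomorphic to $(Y,\nu,S)$ for some invariant measure $\nu$. Following Quas and Soo \cite{QS}, we call $(Y,S)$ {\df universal} if every ergodic system of entropy less than $\htop(S)$ embeds into it, and {\df fully universal} if $\nu$ can always be chosen with full support. For minimal systems the two properties coincide.

Krieger proved that full shifts and mixing shifts of finite type are universal, and asked which homeomorphisms share this property \cite{Kr70,Kr75}; see \cite[Section 2]{QS}. A version of the question appears again, posed by Rodriguez Hertz, in the problem list \cite[Section 5.3]{list}. We show that it has no answer simpler than the definition.

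Recall that a subset of a Polish space is $\SI$ if it is the projection of a coanalytic set, and $\PI$ if its complement is $\SI$. A set in one of these classes is {\df complete} if every set in the class is its preimage under a Borel map. A complete set never belongs to the dual class. We give the space of subshifts the Hausdorff metric, and the space $\Diff(M)$ the $C^\infty$ topology.

\begin{theorem}\label{result-univ}
The universal minimal subshifts of $\{0,1\}^\Z$ form a complete $\PI$ set. So do the universal elements of $\Diff(M)$, for every closed manifold $M$ of dimension at least three.
\end{theorem}

The definition of universality has the form ``for every system there exists an embedding'', and Theorem \ref{result-univ} says that neither quantifier can be removed or the order reversed. Consider any condition that asserts the existence of auxiliary objects, such as gap functions, measures, subsystems or families of orbit segments, having a Borel or coanalytic property. Such a condition is $\SI$, so it cannot be equivalent to universality or to full universality. The bound on the dimension is sharp (Section \ref{non-examples}).

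Earlier work on Krieger's question has produced increasingly general sufficient conditions. Lind and Thouvenot \cite{LT} treated hyperbolic automorphisms of the two-torus. Quas and Soo \cite{QS} treated all toral automorphisms, and conjectured that almost weak specification suffices. Their conjecture was proved by Burguet \cite{Bur} and by Chandgotia and Meyerovitch \cite{CM}, who also found a weaker sufficient condition.

The last two papers establish a stronger property that goes back to Hochman \cite{H13}. We call $(Y,S)$ {\df almost Borel universal} if every Borel automorphism without periodic points, whose ergodic measures have entropies bounded by a constant less than $\htop(S)$, embeds into $(Y,S)$ after the removal of a set that is null for all invariant measures. Two homeomorphisms are {\df Borel conjugate} if they are conjugate by a Borel bijection, with no set removed.

\begin{theorem}\label{result-borel}
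Let $M$ be a closed manifold of dimension at least three.
\begin{enumerate}[(a)]
\item The almost Borel universal systems form a complete $\SI$ set, both among the minimal subshifts of $\{0,1\}^\Z$ and in $\Diff(M)$. In each of these spaces there is a universal system that is not almost Borel universal.
\item Some element of $\Diff(M)$ has a Borel conjugacy class that is a complete $\SI$ subset of $\Diff(M)$.
\end{enumerate}
\end{theorem}

In contrast, smooth surface diffeomorphisms are classified up to Borel conjugacy, modulo measures of zero entropy, by numerical invariants \cite{BB}; see also \cite[Section 1.2]{list}. For abstract Borel automorphisms, Clemens \cite{Cl} proved that conjugacy is $\SI$-complete. Like him, we obtain $\SI$-hardness from a theorem of Adams and Kechris \cite{AK} on Borel uniformization. The anti-classification theorems of Foreman, Rudolph and Weiss \cite{FRW,FW} concern measure-theoretic isomorphism, which lies one level lower, among the analytic sets.

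Behind both theorems is the fact that the systems embedding into a subshift can be prescribed almost at will. Let $\mathcal C$ be an isomorphism-invariant class of ergodic systems of entropy less than $h$, and fix $b$ with $\log b>h$. We call $\mathcal C$ {\df analytic} if the measures on $\{1,\dots,b\}^\Z$ that represent its members form an analytic set.

\begin{theorem}\label{result-class}
Let $0<h<\infty$, and let $W$ be an ergodic system of zero entropy. Suppose that $\mathcal C$ contains every ergodic system of entropy less than $h$ that has $W$ as a factor. The following are equivalent.
\begin{enumerate}[(a)]
\item The class $\mathcal C$ is analytic.
\item There is a minimal subshift of entropy $h$ such that an ergodic system of entropy less than $h$ embeds into it if and only if it belongs to $\mathcal C$.
\end{enumerate}
\end{theorem}

The method also controls multiplicities.

\begin{corollary}\label{cor-one}
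Let $X$ be an ergodic system of entropy less than $h<\infty$, and let $n\ge0$ be an integer. There is a minimal subshift of entropy $h$ that has exactly $n$ invariant measures isomorphic to $X$, and into which every other ergodic system of entropy less than $h$ embeds.
\end{corollary}

The case $n=0$ shows that universality cannot be verified on any proper subclass of test systems. The case $n=1$ gives a universal subshift into which two disjoint copies of $X$ do not embed.

Previous realization theorems deal with a single system (the Jewett--Krieger theorem \cite{Kr72}), with countable families (Kornfeld and Ormes \cite{KO}), with closed faces of a simplex of invariant measures (Downarowicz \cite{D08}), and with all systems whose entropy lies in an interval (Downarowicz and Serafin \cite{DS}). Shilon and Weiss \cite{SW} built minimal subshifts on $a$ symbols that contain every ergodic system of entropy less than $\log a-\e$.

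In Section \ref{section-general} we state a general result, Theorem \ref{result-gen}, and in Section \ref{section-examples} we deduce from it everything stated above. Section \ref{section-hier} reduces Theorem \ref{result-gen} to two propositions, which are proved in Sections \ref{section-markers} and \ref{section-record}. Section \ref{section-minimal} makes the examples minimal.

\section{Borel systems and their closures}\label{section-general}

A {\df Borel system} is a Borel automorphism of a standard Borel space. It is {\df free} if it has no periodic points. Measures are Borel probability measures. An invariant Borel set is {\df full} if every invariant measure gives it measure one. An {\df almost Borel embedding} is an equivariant Borel injection defined on a full set. It is an {\df almost Borel isomorphism} if its image is also full. We write $\Psi(\Omega)$ for the image of an almost Borel embedding $\Psi$ of $\Omega$; this is a Borel set by the Lusin--Souslin theorem.

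\begin{theorem}[Hochman \cite{H13,H19}]\label{hochman}
Let $\Sigma$ be an infinite mixing shift of finite type.
\begin{enumerate}[(a)]
\item A free Borel system whose ergodic measures all have entropy less than $\htop(\Sigma)$ has an almost Borel embedding into $\Sigma$.
\item A Borel system with no invariant measure has an everywhere defined Borel embedding into $\Sigma$.
\end{enumerate}
\end{theorem}

Two free systems that admit almost Borel embeddings into each other are almost Borel isomorphic \cite{H13}.

Subshifts are two-sided, non-empty and over finite alphabets, and every shift map is denoted by $\sigma$. We use the following standard facts without comment; see \cite{Buz,FRW,Kec}. The ergodic measures of a subshift form a Borel set, and entropy is a Borel function on it. The points generic for some ergodic measure form a full set, on which the map sending $x$ to its measure $\mu_x$ is Borel. Isomorphism of measure-preserving systems is an analytic relation. We write $\Baire=\N^\N$.

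Our general result places a Borel system inside a compact one, with control on all the measures that are added. It includes a parameter, which will later range over trees.

\begin{theorem}\label{result-gen}
Let $0<h<\infty$, and let $W$ be an ergodic system of zero entropy. Let $\Omega$ be a free Borel system whose ergodic measures all have entropy less than $h$, and let $c$ be an invariant Borel map from $\Omega$ to a compact metric space $C$. Then there exist
\begin{itemize}
\item a finite alphabet $\Alp$ and a closed $(\id\times\sigma)$-invariant set $Y\subset C\times\Alp^\Z$,
\item a subshift $Y_*\subset\Alp^\Z$ of entropy $h$ with $C\times Y_*\subset Y$, and
\item an almost Borel embedding $\Psi$ of $\Omega$ into $Y$ whose first coordinate is $c$,
\end{itemize}
such that every ergodic measure $\nu$ on $Y$ has the following properties.
\begin{enumerate}[(i)]
\item Either $\nu$ is carried by $\Psi(\Omega)$, or $W$ is a factor of $\nu$.
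\item If $\nu$ has entropy at least $h$, then $\nu$ is carried by $C\times Y_*$.
\end{enumerate}
\end{theorem}

By (i), no ergodic measure on $Y$ is atomic. Hence each fibre $Y_p:=\{y:(p,y)\in Y\}$ is a subshift without periodic points, and by (ii) its entropy is $h$.

Downarowicz \cite{D06} showed that zero-dimensional systems without periodic points have minimal models with the same invariant measures. We need a version that preserves the alphabet and is Borel in the system.

\begin{proposition}\label{minimal}
There is a Borel map $Y\mapsto Y^{\min}$ that assigns to each subshift $Y\subset\Alp^\Z$ without periodic points a minimal subshift $Y^{\min}\subset\Alp^\Z$ almost Borel isomorphic to $Y$.
\end{proposition}

By the variational principle, $Y^{\min}$ and $Y$ have the same entropy.

\section{Examples}\label{section-examples}

\subsection{Subshifts}

\begin{proof}[Proof of Theorem \ref{result-class}]
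Condition (b) implies (a) because isomorphism is an analytic relation. Conversely, suppose that the set of measures representing members of $\mathcal C$ is the projection of a Borel set $R$ of pairs $(\mu,v)$, with $v\in\Baire$. Let
\[
\Omega:=\{(x,v): x\text{ is generic for a measure $\mu$ with }(\mu,v)\in R\},
\]
with the shift acting on $x$. This is a free Borel system whose ergodic measures represent exactly $\mathcal C$. Apply Theorem \ref{result-gen} with $C$ a point. Every member of $\mathcal C$ embeds into $Y$. By (i) and the hypothesis on $W$, every ergodic measure on $Y$ of entropy less than $h$ belongs to $\mathcal C$. Thus $Y^{\min}$ satisfies (b).
\end{proof}

For instance, the systems that are not measure-distal form an analytic class \cite{BF}, which contains all extensions of any weakly mixing $W$. So there is a minimal subshift of entropy $h$ that omits, among the systems of smaller entropy, precisely the distal ones.

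\begin{proof}[Proof of Corollary \ref{cor-one}]
Since $X$ has only countably many eigenvalues, some irrational rotation $W$ is not a factor of $X$. Fix $b$ with $\log b>h$. The measures on $\{1,\dots,b\}^\Z$ isomorphic to $X$ form a Borel set, because orbits of Polish group actions are Borel \cite[Theorem 15.14]{Kec}. Let $\Omega$ consist of the points generic for the remaining non-atomic ergodic measures of entropy less than $h$, together with $n$ disjoint copies of the set of generic points of one measure isomorphic to $X$. Apply Theorem \ref{result-gen} with $C$ a point. By (i), every measure on $Y$ isomorphic to $X$ is carried by $\Psi(\Omega)$, so there are exactly $n$ of them. Now pass to $Y^{\min}$.
\end{proof}

\subsection{Diffeomorphisms}

Lin and Tian \cite{LinTian} recently disproved Katok's intermediate entropy conjecture by adding to a horseshoe a transverse drift that vanishes on a chosen subshift. We use their idea, keeping track of the dependence on the subshift.

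\begin{lemma}\label{smooth}
Let $M$ be a closed manifold of dimension $d\ge3$, and let $\Alp$ be a finite alphabet. There are an open set $O\subset M$ and a continuous map $Y\mapsto f_Y$ from the subshifts of $\Alp^\Z$ to $\Diff(M)$ with the following property. The map $f_Y$ is the identity off $O$, and $O$ contains a compact invariant set, topologically conjugate to $Y$, that carries every invariant measure on $O$.
\end{lemma}

\begin{proof}
Work in a chart $\R^{d-1}\times\R$. Let $B$ be the open unit ball of $\R^{d-1}$, and put $O:=B\times(-1,1)$. The standard horseshoe construction gives a smooth family $(g_t)_{t\in\R}$ of diffeomorphisms of $\R^{d-1}$, supported in a fixed compact subset of $B$, such that $g_t=\id$ for $|t|\ge1/2$ and $g_0$ has a compact invariant set in $B$ conjugate to $\Alp^\Z$. We identify this set with $\Alp^\Z$.

Choose smooth functions $b_n\ge0$, compactly supported in $O$, such that the sets $\{b_n>0\}$ form a base for $O$. Put
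\[
\varphi_Y:=\sum_n\e_n\operatorname{dist}(\operatorname{supp}b_n,\,Y\times\{0\})\,b_n .
\]
Here the numbers $\e_n>0$ are so small that the series converges in $C^\infty$ uniformly in $Y$, and $|\partial_t\varphi_Y|\le1/2$. Then $\varphi_Y$ depends continuously on $Y$, and is positive exactly on $O\setminus(Y\times\{0\})$. Define
\[
f_Y(x,t):=\big(g_tx,\ t+\varphi_Y(g_tx,t)\big).
\]
This is a composition of two diffeomorphisms. It is the identity off $O$, and acts as the shift on $Y\times\{0\}$. The increment $\varphi_Y(g_tx,t)$ of the coordinate $t$ is non-negative and has integral zero for every invariant measure. So for an invariant measure on $O$, almost every point satisfies $(g_tx,t)\in Y\times\{0\}$, that is, $t=0$ and $x\in Y$.
\end{proof}

Thus the examples in Theorem \ref{result-class} and Corollary \ref{cor-one} also occur on every closed manifold of dimension at least three, with only fixed points as additional ergodic measures.

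\subsection{Trees}

Let $\Tr$ be the compact space of trees on $\N\times\N$. For $\tau\in\Tr$, let $[\tau]\subset\Baire\times\Baire$ be its closed set of branches. Put
\begin{align*}
\FP&:=\{\tau:\text{for every $u\in\Baire$ there is $v\in\Baire$ with }(u,v)\in[\tau]\},\\
\FBU&:=\{\tau:\text{some Borel $f:\Baire\to\Baire$ has }(u,f(u))\in[\tau]\text{ for all }u\}.
\end{align*}
The set $\FP$ is a complete $\PI$ set. Indeed, every $\PI$ subset of $\Baire$ has the form $\{z:\forall u\,\exists v\ (z,u,v)\in F\}$ with $F$ closed, and the sections of $F$ are given by trees that depend continuously on $z$. The set $\FBU$ is a complete $\SI$ set \cite[Section 5]{AK}. In particular, $\FBU$ is a proper subset of $\FP$.

Fix $h\in(0,\log2)$ and a Borel injection $\theta:\Baire\to(h/2,3h/4)$. Let $U\subset\{0,1\}^\Z$ be the set of points $x$ generic for a non-atomic ergodic measure of entropy $e(x)<h$. Define
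\[
\Omega:=\big\{(\tau,x,v)\in\Tr\times U\times\Baire:\ e(x)\notin\theta(\Baire)\ \text{ or }\ (\theta^{-1}(e(x)),v)\in[\tau]\big\},
\]
with the shift acting on $x$. Apply Theorem \ref{result-gen} with $C=\Tr$, with $c(\tau,x,v)=\tau$, and with $W$ an irrational rotation. We obtain an embedding $\Psi$ and subshifts $Y_\tau\supset Y_*$.

The projection of $Y$ to $\Alp^\Z$ is a subshift of entropy $h<\log 2$ without periodic points. By Krieger's embedding theorem \cite{Kr82}, it is conjugate to a subshift of $\{0,1\}^\Z$. So we may assume that $\Alp=\{0,1\}$. For each word, the set of $\tau$ such that the word occurs in $Y_\tau$ is closed. Hence $\tau\mapsto Y_\tau$ is Borel.

\begin{lemma}\label{trees}
Let $S$ be a homeomorphism of a compact metric space $Z$ with $\htop(S)=h$. Suppose that $Z$ is the disjoint union of two invariant Borel sets, the first almost Borel isomorphic to $Y_\tau$, and the second carrying no ergodic measure of entropy greater than $h/2$. Then:
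\begin{enumerate}[(a)]
\item $S$ is universal if and only if $\tau\in\FP$;
\item $S$ is almost Borel universal if and only if $\tau\in\FBU$. In that case $U$ has an almost Borel embedding into $Y_\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
We identify the first set with $\{\tau\}\times Y_\tau$, on a full set. The ergodic measures of $\Omega$ over $\tau$ have the form $\delta_\tau\times\mu\times\delta_v$. For $u\in\Baire$, let $\pi_u$ be the Bernoulli measure on $\{0,1\}^\Z$ with entropy $\theta(u)$ and $\pi_u(x_0=1)<1/2$.

Suppose that a measure $\nu$ on $Z$ is isomorphic to $\pi_u$. Its entropy exceeds $h/2$, so it lives on $Y_\tau$. A Bernoulli shift has no non-trivial factor of zero entropy, so $\nu$ is carried by $\Psi(\Omega)$. Therefore
\begin{equation}\label{witness}
\nu=\Psi_*(\delta_\tau\times\mu\times\delta_v)\quad\text{for some $\mu$ and some $v$ with }(u,v)\in[\tau].
\end{equation}

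(a) If $S$ is universal, then \eqref{witness} shows that $\tau\in\FP$. Conversely, suppose that $\tau\in\FP$. By Krieger's generator theorem, any ergodic system of entropy less than $h$ is isomorphic to a measure $\mu$ on $U$. There is a $v$ such that $\delta_\tau\times\mu\times\delta_v$ is carried by $\Omega$, and $\Psi$ sends this measure into $Y_\tau$.

(b) Suppose that $f$ witnesses $\tau\in\FBU$. Put $v(x):=f(\theta^{-1}(e(x)))$ if $e(x)\in\theta(\Baire)$, and let $v(x)$ be a fixed point of $\Baire$ otherwise. Then $x\mapsto\Psi(\tau,x,v(x))$ is an almost Borel embedding of $U$ into $Y_\tau$. By Theorem \ref{hochman}(a), every free Borel system with entropies less than $h$ has an almost Borel embedding into $U$. So $S$ is almost Borel universal.

Conversely, suppose that $S$ is almost Borel universal. The points generic for one of the measures $\pi_u$ form a free Borel system with entropies at most $3h/4$. Let $\phi$ be an almost Borel embedding of this system into $Z$. Let $v(x)$ be the third coordinate of $\Psi^{-1}(\phi(x))$, wherever this is defined. By \eqref{witness}, the Borel function $v$ is $\pi_u$-almost everywhere equal to a constant $f(u)$, and $(u,f(u))\in[\tau]$. For a Borel set $B\subset\Baire$ we have $f^{-1}(B)=\{u:\pi_u(v^{-1}B)=1\}$. Hence $f$ is Borel, and $\tau\in\FBU$.
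\end{proof}

\begin{proof}[Proof of Theorem \ref{result-univ} and Theorem \ref{result-borel}(a)]
We begin with the upper bounds. Topological entropy is a finite Borel function on both spaces, and minimality is a Borel property of subshifts. A system $S$ is universal if and only if every non-atomic ergodic measure $\mu$ on a full shift, with entropy less than $\htop(S)$, is isomorphic to some $S$-invariant measure. The last clause is analytic in $(\mu,S)$, so universality is $\PI$.

By Theorem \ref{hochman}(a), $S$ is almost Borel universal if and only if the free part of each mixing shift of finite type of smaller entropy has an almost Borel embedding into $S$. There are countably many such shifts. The existence of one embedding means that there are codes for an invariant Borel set and a Borel map on it, such that the map is injective and equivariant and the complement of the set is null for every non-atomic invariant measure. Being such a code is a coanalytic condition \cite[Section 35.B and Theorem 29.26]{Kec}. So almost Borel universality is $\SI$.

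For the lower bounds, fix an infinite mixing shift of finite type $\Sigma_0\subset\{2,3\}^\Z$ of entropy at most $h/2$. Using Lemma \ref{smooth} with the alphabet $\{0,1,2,3\}$, put
\[
f_\tau:=f_{Y_\tau\cup\Sigma_0}.
\]
The maps $\tau\mapsto Y_\tau^{\min}$ and $\tau\mapsto f_\tau$ are Borel, and Lemma \ref{trees} applies to their values. Under either map, the preimage of the universal systems is $\FP$, and the preimage of the almost Borel universal systems is $\FBU$. This proves completeness. Any $\tau\in\FP\setminus\FBU$ gives systems that are universal but not almost Borel universal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{result-borel}(b)]
Borel conjugacy is $\SI$, by the same use of codes for a map and its inverse. Let $\tau_0$ be the full tree, which belongs to $\FBU$. We claim that $f_\tau$ is Borel conjugate to $f_{\tau_0}$ if and only if $\tau\in\FBU$. The forward implication follows from Lemma \ref{trees}(b).

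Suppose that $\tau\in\FBU$. The periodic points of $f_\tau$ are those of $\Sigma_0$ and the points outside $O$, and the dynamics on them does not depend on $\tau$. Let $F_\tau$ be the set of non-periodic points. Up to a set carrying no invariant measure, $F_\tau$ splits into a part whose ergodic measures have entropy less than $h$ and a part whose ergodic measures have entropy $h$. The first part embeds into $U$ by Theorem \ref{hochman}(a), and $U$ embeds into it by Lemma \ref{trees}(b). So it is almost Borel isomorphic to $U$. The second part can be taken inside $Y_*$ and independent of $\tau$, by Theorem \ref{result-gen}(ii). We conclude that
\[
F_\tau=F\sqcup N\quad\text{and}\quad F_{\tau_0}=F'\sqcup N',
\]
where $F$ and $F'$ are Borel conjugate, and $N$ and $N'$ carry no invariant measure.

By Theorem \ref{hochman}(b), the union of countably many disjoint copies of $N'$ embeds into the free part of $\Sigma_0$, and hence into $F_\tau$. Shifting these copies shows that $F_\tau\cong F_\tau\sqcup N'$. In the same way, $F_{\tau_0}\cong F_{\tau_0}\sqcup N$. Thus $F_\tau\cong F\sqcup N\sqcup N'\cong F_{\tau_0}$, which proves the claim.
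\end{proof}

\subsection{Non-examples}\label{non-examples}

Theorems \ref{result-univ} and \ref{result-borel}(a) fail for surfaces. A universal surface diffeomorphism $f$ of positive entropy has totally ergodic measures with entropies tending to $\htop(f)$. Conversely, such measures are hyperbolic by Ruelle's inequality, and Buzzi \cite[Theorem 1.6]{Buz} showed that $f$ then contains, on a full set, a mixing Markov shift of entropy $\htop(f)$. It follows from \cite{H13} that $f$ is almost Borel universal. So on surfaces the two notions agree and define an analytic set.

The extra measures in Theorem \ref{result-gen} cannot be avoided altogether. Serafin \cite{Ser} proved that no compact system of zero topological entropy contains every ergodic system of zero entropy. Hence the points generic for non-atomic ergodic measures of zero entropy form a Borel system that is not almost Borel isomorphic to any compact system.

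Our diffeomorphisms are dissipative. We do not know whether Theorem \ref{result-univ} holds for volume-preserving diffeomorphisms.

\section{Hierarchies}\label{section-hier}

\subsection{Basic idea}

By Hochman's theorem, $\Omega$ may be placed inside a shift space. The difficulty is that its closure will usually carry many unwanted measures. We therefore attach to each point a nested sequence of sets of markers before taking the closure.

The markers are chosen so that a sequence of points can approach a point with the wrong statistics only if the markers of some level recede to infinity. Between consecutive markers of each level we write a word from $W$. When the markers recede, these words become an entire orbit of $W$. Consequently every unwanted measure has $W$ as a factor. All of this information has to fit into a finite alphabet at an arbitrarily small cost in entropy.

\subsection{Two propositions}

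A {\df hierarchy} is a decreasing sequence $H=(H_0,H_1,\dots)$ of subsets of $\Z$. We regard it as a point of the compact space $(\{0,1\}^\Z)^\N$, on which the shift acts. Given positive integers $L=(L_0,L_1,\dots)$, let $\Hier(L)$ be the set of hierarchies such that each $H_k$ is unbounded above and below, and distinct elements of $H_k$ differ by at least $L_k$. A {\df $\boldsymbol k$-block} is an interval $[m,m')$ between consecutive elements of $H_k$. Each $(k+1)$-block is a union of $k$-blocks.

\begin{proposition}[Markers]\label{markers}
Let $X$ be a subshift, let $E$ be a Borel set of non-atomic ergodic measures on $X$, and let $c$ be a Borel map from $E$ to a compact metric space. For every $L$ there are an invariant Borel set $X_E\subset X$ and an equivariant Borel map $H:X_E\to\Hier(L)$ with the following properties.
\begin{enumerate}[(a)]
\item Each $x\in X_E$ is generic for a measure $\mu_x\in E$, and $\mu(X_E)=1$ for all $\mu\in E$.
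\item If $x^i\in X_E$, $x^i\to x$ and $H(x^i)\to H\in\Hier(L)$, then $x\in X_E$, $H(x)=H$ and $c(\mu_{x^i})\to c(\mu_x)$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Recording]\label{record}
Let $W$ be an ergodic system of zero entropy. There are subshifts $V_1\supset V_2\supset\cdots$ with the following properties.
\begin{enumerate}[(a)]
\item We have $\htop(V_D)\to0$, and every ergodic measure on $V_\infty:=\bigcap_DV_D$ is isomorphic to $W$.
\item For each $D$ there are $L$ and an equivariant Borel map $\Phi:\Hier(L)\to V_D$ such that every ergodic measure on the closure of the graph of $\Phi$ either is carried by the graph, or projects to a measure on $V_D$ having $W$ as a factor.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{result-gen}]
The $\beta$-shift has entropy $\log\beta$, increases with $\beta$, and is a mixing shift of finite type for a dense set of $\beta>1$ \cite{Par}. Hence there are a subshift $X$ of entropy $h$ and mixing shifts of finite type $X_m\subset X$ whose entropies satisfy $0=h_0<h_1<h_2<\cdots$ and $h_m\to h$, where $m\ge1$. Choose $D_m\to\infty$ with
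\begin{equation}\label{budget}
h_m+\htop(V_{D_m})<h.
\end{equation}

By Theorem \ref{hochman}(a), we may assume that $\Omega$ consists of points of a full shift that are generic for ergodic measures. Let $\Omega_m$ be the set of those whose measure has entropy in $[h_{m-1},h_m)$. Applying the same theorem again, we may regard $\Omega_m$ as an invariant Borel subset of $X_m$. Let $E_m$ be the Borel set of ergodic measures carried by $\Omega_m$. For $\mu\in E_m$, the function $c$ is $\mu$-almost everywhere equal to a constant $c(\mu)$, which is a Borel function of $\mu$.

Take $L$ and $\Phi$ from Proposition \ref{record} with $D=D_m$. Then take $H$ from Proposition \ref{markers}, applied to $X_m$, $E_m$, $c$ and this $L$. The set
\[
\Omega_m':=\{x\in\Omega_m\cap X_{E_m}:c(x)=c(\mu_x)\}
\]
is full in $\Omega_m$. On it define
\[
\Psi(x):=\big(c(x),\,x,\,\Phi(H(x))\big)\in C\times X_m\times V_{D_m}.
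\]
The second coordinate determines the entropy of $\mu_x$, and hence $m$. So these maps together form an almost Borel embedding of $\Omega$. Let $Y^{(m)}$ be the closure of $\Psi(\Omega'_m)$, and put
\[
Y_*:=X\times V_\infty,\qquad Y:=(C\times Y_*)\cup\bigcup_mY^{(m)}.
\]
The subshift $Y_*$ has entropy $h$. The set $Y$ is closed, since a limit of points $y_i\in Y^{(m_i)}$ with $m_i\to\infty$ lies in $C\times Y_*$.

Let $\nu$ be an ergodic measure on $Y$. If it is carried by $C\times Y_*$, then it has $W$ as a factor and there is nothing to prove. Otherwise it is carried by some $Y^{(m)}$. Its entropy is then less than $h$ by \eqref{budget}, which proves (ii).

To prove (i), lift $\nu$ to an ergodic measure $\tilde\nu$ on the closure of $\{(\Psi(x),H(x)):x\in\Omega_m'\}$, and write the points of this closure as $(p,x,v,H)$. The distribution of $(H,v)$ is an ergodic measure on the closure of the graph of $\Phi$. Suppose that $W$ is not a factor of $\nu$. By Proposition \ref{record}(b), almost surely $H\in\Hier(L)$ and $v=\Phi(H)$. By Proposition \ref{markers}(b), almost surely $x\in X_{E_m}$, $H=H(x)$ and $p=c(\mu_x)$. The distribution $\mu$ of $x$ is ergodic, so $\mu_x=\mu$ almost surely, and therefore $\mu\in E_m$. It follows that almost surely $x\in\Omega_m'$ and $(p,x,v)=\Psi(x)$.
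\end{proof}

\section{Markers that certify a measure}\label{section-markers}

In this section we prove Proposition \ref{markers}. Enumerate the cylinder sets of $X$ as $B_0,B_1,\dots$. For a finite interval $I\subset\Z$, put
\[
\mathrm A_I(j,x):=\frac1{|I|}\,\#\{n\in I:\sigma^nx\in B_j\}.
\]
A {\df test of order $\boldsymbol k$} is a triple $\gamma=(r,N,K)$, where $r=(r_0,\dots,r_k)$ is a rational vector, $N$ is a positive integer, and $K\subset X$ is a clopen set with $K\cap\sigma^{-n}K=\emptyset$ for $0<n<N$. An interval $I$ is {\df bad} for $(x,\gamma)$ if $|I|\ge N$ and
\[
|\mathrm A_I(j,x)-r_j|>2^{1-k}\quad\text{for some }j\le k.
\]
For fixed $I$ and $\gamma$, this is a clopen condition on $x$. Hence the set
\[
G(\gamma):=\{x\in K:\text{no interval containing $0$ is bad for }(x,\gamma)\}
\]
is closed. The important feature of this definition is that a bad interval excludes \emph{all} of its points from being markers. There are countably many tests of each order, and we fix an enumeration of them.

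Consider the following countably many Borel subsets of $E$:
\begin{itemize}
\item the sets $\{\mu:|\mu(B_j)-q|\le2^{-k}\}$, for $j,k\in\N$ and rational $q$;
\item the sets $\{\mu:\mu(G(\gamma_0)\cap\dots\cap G(\gamma_k))>0\}$, for finite sequences of tests;
\item the preimages under $c$ of the members of a countable base.
\end{itemize}
There is a Polish topology on $E$, with the same Borel sets, in which all of them are clopen \cite[Section 13.A]{Kec}. Every Polish space is a continuous bijective image of a closed subset of $\Baire$ \cite[Theorem 7.9]{Kec}. We thus obtain a closed set $P\subset\Baire$ and a Borel isomorphism $a\mapsto\mu_a$ from $P$ onto $E$, under which each of the listed sets pulls back to a clopen subset of $P$. In particular, $a\mapsto c(\mu_a)$ is continuous.

\begin{lemma}\label{tests}
For $a\in P$ and $k\ge0$ one can choose tests $\gamma_k(a)=(r,N,K)$ of order $k$, locally constant in $a$, such that:
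\begin{enumerate}[(1)]
\item $N\ge\max(L_k,a_k)$;
\item $|r_j-\mu_a(B_j)|\le2^{-k}$ for all $j\le k$;
\item the set $G_k(a):=G(\gamma_0(a))\cap\dots\cap G(\gamma_k(a))$ has positive $\mu_a$-measure.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $k$, with $G_{-1}(a):=X$. Choose $r$ satisfying (2). By the ergodic theorem for $\sigma$ and $\sigma^{-1}$, for $\mu_a$-almost every $x$ we have $\mathrm A_I(j,x)\to\mu_a(B_j)$ as $|I|\to\infty$ through intervals containing $0$. So for some $N$ satisfying (1), there is a subset of $G_{k-1}(a)$ of positive measure on which $|\mathrm A_I(j,x)-r_j|\le2^{1-k}$ for all $j\le k$ and all $I\ni0$ with $|I|\ge N$. The non-periodic points are covered by countably many clopen sets $K$ with $K\cap\sigma^{-n}K=\emptyset$ for $0<n<N$. One of them meets this subset in positive measure.

Thus some test satisfies (1)--(3), and we let $\gamma_k(a)$ be the first one. On an open set where $\gamma_0,\dots,\gamma_{k-1}$ are constant, conditions (1)--(3) on any given test are clopen in $a$. Hence $\gamma_k$ is locally constant.
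\end{proof}

For $x\in X$ and $a\in P$, define a hierarchy $H(x,a)$ by
\[
H_k(x,a):=\{n\in\Z:\sigma^nx\in G_k(a)\}.
\]
By (1), distinct elements of $H_k(x,a)$ differ by at least $\max(L_k,a_k)$.

\begin{lemma}\label{certify}
If $H(x,a)\in\Hier(L)$, then $x$ is generic for $\mu_a$.
\end{lemma}

\begin{proof}
Let $j\le k$ and $n\in H_k(x,a)$. No interval $[n,n+\ell)$ is bad for $(x,\gamma_k(a))$. So by (2), every limit point of $\mathrm A_{[n,n+\ell)}(j,x)$ as $\ell\to\infty$ is within $3\cdot2^{-k}$ of $\mu_a(B_j)$. These limit points do not depend on $n$. Now let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{markers}]
Let $X_E$ be the set of $x$ such that $H(x,a)\in\Hier(L)$ for some $a\in P$. By Lemma \ref{certify}, this $a$ is determined by $\mu_a=\mu_x$. Hence $X_E$ is an invariant Borel set, and $H(x):=H(x,a)$ is an equivariant Borel map. By (3) and ergodicity, $\mu_a(X_E)=1$ for all $a\in P$. This proves (a).

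Let $x^i\to x$ and $H(x^i)\to H\in\Hier(L)$, and write $\mu_{x^i}=\mu_{a^i}$. Fix $k$ and two distinct elements of $H_k$. They belong to $H_k(x^i)$ for all large $i$, so their distance is an upper bound for $a^i_k$. Each coordinate of $a^i$ is therefore bounded, and the sequence $(a^i)$ is relatively compact in $P$. Pass to a subsequence with $a^i\to a\in P$. We claim that
\begin{equation}\label{same}
H_k=H_k(x,a)\quad\text{for every }k.
\end{equation}

For large $i$ we have $\gamma_j(a^i)=\gamma_j(a)$ for all $j\le k$. Since $G_k(a)$ is closed, it follows that $H_k\subset H_k(x,a)$.

Suppose that $n\in H_k(x,a)\setminus H_k$. For large $i$ the point $\sigma^nx^i$ lies in the clopen sets of all the tests $\gamma_0(a),\dots,\gamma_k(a)$, but not in $G_k(a)$. So there is an interval $I^i\ni n$ that is bad for $(x^i,\gamma_j(a))$ for some $j\le k$. No interval containing $n$ is bad for $x$ and any of these tests, and badness of a fixed interval is a clopen condition. Therefore $|I^i|\to\infty$. But $I^i$ is disjoint from $H_k(x^i)$. Passing to the limit, we find that $H_k$ is disjoint from $[n,\infty)$ or from $(-\infty,n]$. This contradicts $H\in\Hier(L)$, and proves \eqref{same}.

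Thus $x\in X_E$, $H(x)=H$ and $\mu_x=\mu_a$. In particular $a$ does not depend on the subsequence, so the whole sequence $(a^i)$ converges to $a$. By continuity, $c(\mu_{x^i})\to c(\mu_x)$.
\end{proof}

\section{Recording a hierarchy}\label{section-record}

In this section we prove Proposition \ref{record}. Storing the data of each level in places left vacant by the lower levels is a familiar device from the theory of symbolic extensions; see \cite{BD}.

By the Jewett--Krieger theorem \cite{Kr72}, we may take $W$ to be a uniquely ergodic subshift. Its topological entropy is zero, so the number $\rho(\ell)$ of its words of length $\ell$ grows subexponentially. Fix a point $w\in W$. If $K\subset\Z$ is unbounded in both directions, define a sequence $t(K)$ by
\[
t(K)_n:=w_{n-m},\qquad m:=\max\big(K\cap(-\infty,n]\big).
\]
On any interval that avoids $K$, or lies between two consecutive elements of $K$ with the left one included, $t(K)$ is a word of $W$.

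\begin{proof}[Proof of Proposition \ref{record}: the subshifts $V_D$]
Let $V_D$ be the set of pairs $(t,s)$, where $t$ is a sequence in the alphabet of $W$ and $s\in\{0,1,2\}^\Z$, such that:
\begin{itemize}
\item the non-zero symbols of $s$ are at distance at least $D$ from each other;
\item on every finite interval where $s$ does not take the value $2$, the sequence $t$ is a word of $W$.
\end{itemize}
These subshifts decrease with $D$. In a point of $V_\infty$, the sequence $s$ has at most one non-zero symbol. So an invariant measure on $V_\infty$ has $s\equiv0$ and $t\in W$ almost surely, and is isomorphic to $W$. Entropy is continuous along decreasing sequences of subshifts, so $\htop(V_D)\to\htop(V_\infty)=0$. This proves (a).
\end{proof}

\begin{proof}[Proof of Proposition \ref{record}: definition of $\Phi$]
Fix $D$, and put $b_k(\ell):=\lfloor2^{-k-2}\ell/D\rfloor$. Choose $L_k\ge2^{k+3}D$ so large that $2\rho(\ell)\le2^{b_k(\ell)}$ for all $\ell\ge L_k$. For each $k$ and $\ell\ge L_k$, fix an injection $\kappa_{k,\ell}$ from the set of pairs (word of $W$ of length $\ell$, bit) into $\{0,1\}^{b_k(\ell)}$.

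Let $H\in\Hier(L)$. We assign to each $k$-block $I$ a set $F(I)\subset I$ of {\df slots}. For a $0$-block $I=[m,m')$, let
\[
F(I):=\{m+jD:1\le j\le\lfloor|I|/D\rfloor-1\}.
\]
A $k$-block $I$ {\df uses} the first $\lfloor|F(I)|/2\rfloor$ of its slots. The slots of a $(k+1)$-block are the unused slots of the $k$-blocks that it contains. By induction, every $k$-block satisfies
\begin{equation}\label{slots}
4\le2^{-k-1}|I|/D\le|F(I)|\le(2/3)^k|I|.
\end{equation}
For the last inequality, note that $\lceil n/2\rceil\le2n/3$ when $n\ge2$. It follows from \eqref{slots} that $I$ uses at least $b_k(|I|)$ slots.

The {\df message} of a $k$-block $I$ is the pair
\[
\big(t(H_{k+1})|_I,\ \mathbf 1_{H_{k+1}}(\min I)\big).
\]
Its first entry is a word of $W$, since $I$ lies in a single $(k+1)$-block. Define $s(H)$ as follows. Write $2$ on $H_0$. In the slots used by each $k$-block $I$, write the image of its message under $\kappa_{k,|I|}$, followed by zeros. Write $0$ everywhere else. Finally, put
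\[
\Phi(H):=\big(t(H_0),s(H)\big).
\]
This map is Borel and equivariant. It takes values in $V_D$, because the slots and the points of $H_0$ are at distance at least $D$ from each other.
\end{proof}

\begin{proof}[Proof of Proposition \ref{record}: measures on the closure]
Let $\lambda$ be an ergodic measure on the closure of the graph of $\Phi$. Consider a point $(H,t,s)$ of the closure, and choose $H^i\in\Hier(L)$ with $(H^i,\Phi(H^i))\to(H,t,s)$. Then $H$ is a hierarchy, distinct elements of $H_k$ differ by at least $L_k$, and $H_0=\{n:s_n=2\}$. By recurrence and ergodicity, each $H_k$ is either almost surely empty or almost surely unbounded in both directions.

We will use the following observation. If $H_j$ is unbounded in both directions and $I$ is a $j$-block of $H$, then for all large $i$ the interval $I$ is a $j$-block of $H^i$, with the same subdivision into lower blocks and hence the same slots. Moreover, $s(H^i)$ agrees with $s$ on $I$.

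\emph{Case 1: almost surely no $H_k$ is empty.} Then $H\in\Hier(L)$ and $t=t(H_0)$. The message of any block is the same for $H^i$ as for $H$ when $i$ is large, because the block of the next level containing it is also the same. Hence $s$ agrees with $s(H)$ except possibly at slots that are never used. Such a position is a slot of a $k$-block for every $k$. By \eqref{slots} and the ergodic theorem, the probability that $0$ is a slot of a $k$-block is at most $(2/3)^k$. So almost surely every slot is used, and $(t,s)=\Phi(H)$. Thus $\lambda$ is carried by the graph.

\emph{Case 2: almost surely $H_0$ is empty.} Then $t\in W$. As $W$ is uniquely ergodic, the projection of $\lambda$ to $V_D$ has $W$ as a factor.

\emph{Case 3: for some $k\ge1$, almost surely $H_k$ is empty and $H_{k-1}$ is not.} Let $j<k$, and let $I$ be a $j$-block of $H$. By the observation and the injectivity of $\kappa_{j,|I|}$, the message of $I$ in $H^i$ is the same for all large $i$, and can be read from $s$ once $H_0,\dots,H_j$ are known. Its bit equals $\mathbf 1_{H_{j+1}}(\min I)$. Starting from $H_0=\{n:s_n=2\}$, we can therefore recover $H_1,\dots,H_{k-1}$ in turn from $s$ alone.

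Now concatenate the words in the messages of the $(k-1)$-blocks. The result is a sequence $t'$ that is an equivariant Borel function of $s$. On any finite interval, $t'$ agrees with $t(H^i_k)$ for large $i$, and the interval avoids $H^i_k$ for large $i$ because $H_k$ is empty. So every finite word of $t'$ is a word of $W$, and $t'\in W$. Again the projection of $\lambda$ to $V_D$ has $W$ as a factor.
\end{proof}

\section{Minimal models}\label{section-minimal}

It remains to prove Proposition \ref{minimal}. We follow the scheme of \cite{D06}, inserting all words at sparse places, and store the overwritten symbols by a marker construction as in \cite{Kr82}.

\begin{lemma}\label{insert}
Let $Z$ be a subshift without periodic points, contained in a mixing shift of finite type $\Sigma\subset\Alp^\Z$. Let $n,r\ge1$ and $\e>0$. There are a mixing shift of finite type $\Sigma'\subset\Sigma$ and sliding block codes $\phi,\pi:\Alp^\Z\to\Alp^\Z$ such that:
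\begin{enumerate}[(a)]
\item $\phi(Z)\subset\Sigma'$, and $\pi\phi$ is the identity on $Z$;
\item every word of $\Sigma$ of length $n$ occurs in every point of $\Sigma'$;
\item for each $y\in\Sigma'$, the set of $i$ such that $\pi(y)_i\ne y_i$, or $y|_{[i-r,i+r]}$ is not a word of $Z$, has upper density at most $\e$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to define $\phi$ on $Z$ and $\pi$ on $\Sigma'$, since their local rules can be extended arbitrarily. Passing to a higher block presentation, we may assume that $\Sigma$ is the edge shift of a primitive graph. Choose $g$ such that any two vertices are joined by a path of length $g$.

Fix a simple cycle in the graph, and call a path a {\df run} if all its edges belong to this cycle. Since $Z$ has no periodic points, there is a $j$ such that $Z$ contains no run of length $j$. Since $Z\ne\Sigma$, we have $\htop(Z)<\htop(\Sigma)$ \cite[Corollary 4.4.9]{LM}. After increasing $j$, we may assume that the number of paths of length $q$ containing no run of length $j$ grows at an exponential rate greater than $\htop(Z)$. Indeed, we may force a visit to an edge off the cycle at long regular intervals, and choose the path freely in between.

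Let $u$ be a path that contains all paths of length $n$, starts at a vertex of the cycle, and whose first edge is not on the cycle. Let $P$ be a run of length $J:=|u|+g+2j$ that ends where $u$ starts. For $q\ge j$, put $K:=J+|u|+2g+q$. Fix $q$ so large that the pairs of words of $Z$ of lengths $K$ and $g$ can be coded injectively by paths of length $q$ containing no run of length $j$. Then choose $L\ge K+g+j$ with $(K+g+2r)/L\le\e$.

For a word $z$ of $Z$ with $L\le|z|<2L$, let $z'$ be obtained by deleting its first $K$ and last $g$ edges, and let $Q(z)$ be the code of the deleted pair. Define
\[
b(z):=P\,u\,c_1\,Q(z)\,c_2\,z'\,c_3,
\]
where $c_1,c_2,c_3$ are paths of length $g$ chosen so that $b(z)$ is a closed path. The word $b(z)$ has the same length as $z$, contains $z'$ in its original position, and determines $z$.

Let $\Sigma'\subset\Sigma$ consist of all bi-infinite concatenations of the words $b(z)$. In such a concatenation, a maximal run has length at least $J$ if and only if it contains one of the initial words $P$, and it then ends exactly where $P$ ends. So the decomposition into words $b(z)$ is unique and locally determined. Hence $\Sigma'$ is conjugate to the edge shift of a bouquet of loops, one for each $z$. Loops of lengths $L$ and $L+1$ both occur, so $\Sigma'$ is a mixing shift of finite type. Let $\pi$ replace each $b(z)$ by $z$.

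By Krieger's marker lemma \cite[Lemma 10.1.8]{LM}, some clopen subset of $Z$ is visited by every orbit with gaps between $L$ and $2L-1$. Cut each point of $Z$ at these visits, and let $\phi$ replace each resulting word $z$ by $b(z)$. Then (a) and (b) hold. Each $b(z)$ contains at most $K+g+2r$ positions of the kind described in (c), which gives (c).
\end{proof}

\begin{proof}[Proof of Proposition \ref{minimal}]
Put $\Sigma_1:=\Alp^\Z$ and $\psi_1=\chi_1:=\id$. Suppose that we have a mixing shift of finite type $\Sigma_n$ and sliding block codes $\psi_n,\chi_n$ such that $Z_n:=\psi_n(Y)\subset\Sigma_n$ and $\chi_n\psi_n=\id$ on $Y$. Let $r_n$ be the least integer that exceeds $r_{n-1}$ and the radii of $\psi_n$ and $\chi_n$, where $r_0:=0$. Apply Lemma \ref{insert} to $Z_n\subset\Sigma_n$, with this $n$, with $r=2r_n$, and with
\[
\e=\e_n:=2^{-n}(2r_n+1)^{-2}.
\]
Among the countably many possible triples, let $(\Sigma_{n+1},\phi_n,\pi_n)$ be the first that satisfies the conclusions. Put $\psi_{n+1}:=\phi_n\psi_n$ and $\chi_{n+1}:=\chi_n\pi_n$. Finally, define
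\[
Y^{\min}:=\bigcap_n\Sigma_n .
\]
By (b), every word of $Y^{\min}$ occurs in every point of $Y^{\min}$, so this subshift is minimal. Whether a given triple satisfies (a)--(c) depends only on the earlier choices and on the words of $Y$ of some fixed length. So each $\Sigma_n$ is a locally constant function of $Y$, and $Y\mapsto Y^{\min}$ is Borel.

Let $\psi:=\lim\psi_n$ and $\chi:=\lim\chi_n$, wherever these limits exist coordinatewise. These are equivariant Borel maps. We show that they are mutually inverse on full sets.

Let $\mu$ be an invariant measure on $Y$. We have $\pi_n\psi_{n+1}=\psi_n$ on $Y$, so (c) and the ergodic theorem give
\[
\mu\{x:\psi_{n+1}(x)_0\ne\psi_n(x)_0\}\le\e_n.
\]
By the Borel--Cantelli lemma, $\psi(x)$ exists almost surely, and it lies in $Y^{\min}$. It agrees with $\psi_n(x)$ on $[-r_n,r_n]$ outside a set of measure at most $(2r_n+1)\sum_{m\ge n}\e_m\le2^{1-n}$. Hence almost surely $\chi_n(\psi(x))_0=x_0$ for all large $n$. By invariance, $\chi\psi(x)=x$ almost surely.

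Now let $\nu$ be an invariant measure on $Y^{\min}$. By (c),
\[
\nu\{y:\chi_{n+1}(y)_0\ne\chi_n(y)_0\}\le(2r_n+1)\e_n.
\]
So $\chi(y)$ exists almost surely, and it agrees with $\chi_n(y)$ on $[-r_n,r_n]$ outside a set of measure at most $2^{1-n}$. Also by (c), outside a set of measure at most $\e_n$ the word $y|_{[-2r_n,2r_n]}$ occurs in $Z_n$. When it does, $\chi_n(y)|_{[-r_n,r_n]}$ is a word of $Y$ and $\psi_n(\chi_n(y))_0=y_0$. Therefore, almost surely, for all large $n$ the word $\chi(y)|_{[-r_n,r_n]}$ occurs in $Y$ and $\psi_n(\chi(y))_0=y_0$. By invariance, $\chi(y)\in Y$ and $\psi\chi(y)=y$ almost surely.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} S.~Adams and A.~S. Kechris, Linear algebraic groups and countable Borel equivalence relations, \emph{J. Amer. Math. Soc.} 13 (2000), 909--943.

\bibitem{BF} F.~Beleznay and M.~Foreman, The complexity of the collection of measure-distal transformations, \emph{Ergodic Theory Dynam. Systems} 16 (1996), 929--962.

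\bibitem{BB} M.~Boyle and J.~Buzzi, The almost Borel structure of surface diffeomorphisms, Markov shifts and their factors, \emph{J. Eur. Math. Soc.} 19 (2017), 2739--2782.

\bibitem{BD} M.~Boyle and T.~Downarowicz, The entropy theory of symbolic extensions, \emph{Invent. Math.} 156 (2004), 119--161.

\bibitem{Bur} D.~Burguet, Topological and almost Borel universality for systems with the weak specification property, \emph{Ergodic Theory Dynam. Systems} 40 (2020), 2098--2115.

\bibitem{Buz} J.~Buzzi, The almost Borel structure of diffeomorphisms with some hyperbolicity, arXiv:1403.2616.

\bibitem{list} J.~Buzzi, N.~Chandgotia, M.~Foreman, S.~Gao, F.~Garc\'ia-Ramos, A.~Gorodetski, F.~Le~Ma\^itre, F.~Rodr\'iguez-Hertz and M.~Sabok, Open questions in descriptive set theory and dynamical systems, arXiv:2305.00248.

\bibitem{CM} N.~Chandgotia and T.~Meyerovitch, Borel subsystems and ergodic universality for compact $\Z^d$-systems via specification and beyond, \emph{Proc. London Math. Soc.} 123 (2021), 231--312.

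\bibitem{Cl} J.~D. Clemens, Classifying Borel automorphisms, \emph{J. Symbolic Logic} 72 (2007), 1081--1092.

\bibitem{D06} T.~Downarowicz, Minimal models for noninvertible and not uniquely ergodic systems, \emph{Israel J. Math.} 156 (2006), 93--110.

\bibitem{D08} T.~Downarowicz, Faces of simplexes of invariant measures, \emph{Israel J. Math.} 165 (2008), 189--210.

\bibitem{DS} T.~Downarowicz and J.~Serafin, Universal systems for entropy intervals, \emph{J. Dynam. Differential Equations} 29 (2017), 1411--1422.

\bibitem{FRW} M.~Foreman, D.~J. Rudolph and B.~Weiss, The conjugacy problem in ergodic theory, \emph{Ann. of Math.} 173 (2011), 1529--1586.

\bibitem{FW} M.~Foreman and B.~Weiss, Measure preserving diffeomorphisms of the torus are unclassifiable, \emph{J. Eur. Math. Soc.} 24 (2022), 2605--2690.

\bibitem{H13} M.~Hochman, Isomorphism and embedding of Borel systems on full sets, \emph{Acta Appl. Math.} 126 (2013), 187--201.

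\bibitem{H19} M.~Hochman, Every Borel automorphism without finite invariant measures admits a two-set generator, \emph{J. Eur. Math. Soc.} 21 (2019), 271--317.

\bibitem{Kec} A.~S. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.

\bibitem{KO} I.~Kornfeld and N.~Ormes, Topological realizations of families of ergodic automorphisms, multitowers and orbit equivalence, \emph{Israel J. Math.} 155 (2006), 335--357.

\bibitem{Kr70} W.~Krieger, On entropy and generators of measure-preserving transformations, \emph{Trans. Amer. Math. Soc.} 149 (1970), 453--464.

\bibitem{Kr72} W.~Krieger, On unique ergodicity, in \emph{Proc. Sixth Berkeley Symposium on Mathematical Statistics and Probability}, Vol.~II, 1972, 327--346.

\bibitem{Kr75} W.~Krieger, On generators in ergodic theory, in \emph{Proc. International Congress of Mathematicians (Vancouver, 1974)}, Vol.~2, 1975, 303--308.

\bibitem{Kr82} W.~Krieger, On the subsystems of topological Markov chains, \emph{Ergodic Theory Dynam. Systems} 2 (1982), 195--202.

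\bibitem{LinTian} W.~Lin and X.~Tian, Realizing prescribed entropy functions by smooth diffeomorphisms of closed manifolds of dimension at least three, arXiv:2608.15825.

\bibitem{LM} D.~Lind and B.~Marcus, \emph{An Introduction to Symbolic Dynamics and Coding}, Cambridge University Press, 1995.

\bibitem{LT} D.~A. Lind and J.-P. Thouvenot, Measure-preserving homeomorphisms of the torus represent all finite entropy ergodic transformations, \emph{Math. Systems Theory} 11 (1977/78), 275--282.

\bibitem{Par} W.~Parry, On the $\beta$-expansions of real numbers, \emph{Acta Math. Acad. Sci. Hungar.} 11 (1960), 401--416.

\bibitem{QS} A.~Quas and T.~Soo, Ergodic universality of some topological dynamical systems, \emph{Trans. Amer. Math. Soc.} 368 (2016), 4137--4170.

\bibitem{Ser} J.~Serafin, Non-existence of a universal zero-entropy system, \emph{Israel J. Math.} 194 (2013), 349--358.

\bibitem{SW} O.~Shilon and B.~Weiss, Universal minimal topological dynamical systems, \emph{Israel J. Math.} 160 (2007), 119--141.

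\end{thebibliography}

\end{document}
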